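\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{leftmargin=1.8em}
\setlist[itemize]{leftmargin=1.8em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sharp Sobolev well-posedness for Vlasov--Poisson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Sobolev regularity needed to solve the Vlasov--Poisson equation on $\R^n\times\R^n$ for integrable data with compact support in $v$. The equation is locally well-posed in $H^s$ when $s>(n-1)/2$. When $0<s\le (n-1)/2$, norm inflation occurs and generic data admit no solution in this class. More generally, for $1<p<\infty$, the exponent separating well-posedness from norm inflation in $H^{s,p}$ is $\max\{(n-1)/p,\ 2n/p-n\}$.
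\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the exact range of Sobolev spaces in which the Vlasov--Poisson equation is well-posed. For a distribution $f(t,x,v)$ on $\R\times\R^n\times\R^n$, the equation reads
\begin{equation}\label{eq:VP}\tag{VP}
\left\{
\begin{aligned}
&\rd_t f+v\cdot\nb_x f+E[f]\cdot\nb_v f=0,\\
&E[f]=\kappa K*\rho[f],\qquad \rho[f]=\int_{\R^n}f\,dv,\qquad K(x)=\frac{x}{n\omega_n|x|^n}.
\end{aligned}
\right.
\end{equation}
Here $n\ge1$, $\omega_n$ is the measure of the unit ball, and $\kappa=1$ (plasma) or $\kappa=-1$ (gravitation). All results hold for both signs.

For $1<p<\infty$, let $H^{s,p}$ be the Bessel potential space, so that $H^{s,2}=H^s$. We write
\[
\X^{s,p}=(H^{s,p}\cap L^1)(\R^n\times\R^n),\qquad
\X^{s,p}_Q=\{f\in\X^{s,p}: f=0\text{ for }|v|>Q\}.
\]
A \emph{solution of class $\X^{s,p}$} on an interval $I$ is a bounded map $f:I\to\X^{s,p}_R$, for some $R<\infty$, which is continuous with values in $\mathcal D'$ and satisfies \eqref{eq:VP} in the sense of distributions. We use this notion only when $s>0$ and $s\ge n/p-n/2$. In that range $E[f]f$ is integrable, by \eqref{eq:basic} below. The critical exponent is
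\[
s_c=s_c(n,p):=\max\Big\{\frac{n-1}{p},\ \frac{2n}{p}-n\Big\}.
\]
It equals $(n-1)/p$ for $p\ge 1+1/n$. In particular, $s_c(n,2)=n/2-1/2$.

Our first result is well-posedness above this exponent.

\begin{theorem}\label{thm:main}
Let $n\ge1$, $1<p<\infty$ and $s>s_c$. For any $A,Q>0$, there is $T>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For each $f_0\in\X^{s,p}_Q$ with $\nrm{f_0}_{\X^{s,p}}\le A$, \eqref{eq:VP} has a solution $f\in C([-T,T];\X^{s,p}_{Q+1})$ with $f(0)=f_0$. Its density lies in $L^p([-T,T];C^\alpha(\R^n))$ for some $\alpha>0$.
\item Any solution of class $\X^{s,p}$ with datum $f_0$, on a subinterval containing $0$, coincides with $f$.
\item On this set of data, $f_0\mapsto f$ is continuous from $\X^{s,p}$ to $C([-T,T];\X^{s,p})$.
\end{enumerate}
\end{theorem}

Our second result is ill-posedness for every other positive $s$, including the endpoint.

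\begin{theorem}\label{thm:ill}
Let $n\ge1$, $1<p<\infty$ and $0<s\le s_c$.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Norm inflation)} For each $\eps>0$, there are a non-negative $f_0\in C_c^\infty(\{|(x,v)|<\eps\})$ and $t_*\in(0,\eps]$ such that the smooth solution with datum $f_0$ exists on $[0,t_*]$ and
\[
\nrm{f_0}_{\X^{s,p}}\le\eps,\qquad \nrm{f(t_*)}_{H^{s,p}}\ge\eps^{-1}.
\]
\item \emph{(Non-existence)} Suppose also that $n\ge2$ and $s\ge n/p-n/2$, and let $Q>0$. For all $f_0$ in a dense $G_\delta$ subset of $\X^{s,p}_Q$, there is no $T>0$ for which \eqref{eq:VP} has a solution of class $\X^{s,p}$ on $[0,T]$ with datum $f_0$. The same holds with $\X^{s,p}_Q$ replaced by its cone of non-negative elements.
\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on the two statements are in order.
\begin{itemize}
\item Theorem \ref{thm:main} improves the range $s>n/2-1/4$ ($p=2$, $n\ge3$) of Jeong and Tae \cite{JT}, and the range $s>n/p-1/(2p)$ ($p\ge2$, $n\ge1$) of Tae \cite{Tae}. In three dimensions, the condition in $H^s$ goes from $s>5/4$ to $s>1$, and well-posedness fails in $H^1$.
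\item The condition $s\ge n/p-n/2$ in Theorem \ref{thm:ill}(ii) is automatic if $p\ge2$ or if $s=s_c$.
\item The exponent $2n/p-n$ is critical for the symmetry $f\mapsto\lambda^nf(t,\lambda x,\lambda v)$. The exponent $(n-1)/p$ is critical for taking traces on the set of radial orbits $\{x\wedge v=0\}$, which has codimension $n-1$. Our examples concentrate at the origin and on this set, respectively.
\end{itemize}
\end{remark}

\subsection{Motivation for locating the threshold}

Jeong and Tae \cite{JT} left open whether their exponent $n/2-1/4$ is sharp, and noted the lack of ill-posedness results for \eqref{eq:VP} in Sobolev spaces. The theorems above settle both points. They also enlarge the family of singular structures whose evolution is uniquely determined. For example, taking $p=1+1/n$ in Theorem \ref{thm:main} allows a point singularity $f_0\sim|(x,v)|^{-\beta}$ with any $\beta<n$, whereas \cite{JT,Tae} allow $\beta<n/2+1/4$.

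The number $1/4$ in \cite{JT} comes from a velocity averaging lemma in which the force term is treated as a source. We keep the force in the transport operator, and we gain integrability for the density instead of derivatives. A Strichartz estimate along the true characteristics gives $\rho\in L^p_tH^{s,q}_x$ whenever $s_c<n/q<n/p$. If $s>s_c$, we can choose $q$ with $s>n/q$, and then the force belongs to $L^p_tC^{1,\alpha}_x$.

\subsection{Previous works on well-posedness}

The local theory of classical solutions is developed in \cite{Horst}, and global existence for $n=3$ is proved in \cite{Pf,LP}; see also the book \cite{Glassey}. Loeper \cite{Loeper} proved uniqueness among solutions with bounded density. The results closest to Theorem \ref{thm:main} are those of \cite{JT,Tae} described above. Like Tae, we construct the solution from a fixed point for a macroscopic quantity. He uses the Schauder--Tychonoff theorem for the density, while our map is a contraction for the force.

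Nguyen \cite{Nguyen} proved well-posedness for $n\ge2$ when a weighted H\"older norm of $f_0$ in $v$ belongs to $L^r_x$ for some $r>n$. His argument also uses dispersion along the nonlinear characteristics. His class and ours do not contain each other: he needs no derivatives in $x$, but the point singularities above satisfy his hypothesis only if $\beta<1$. Chen, Jeong, Nguyen and Tae \cite{CJNT} showed that the solution map is discontinuous in $L^p_xL^\infty_v$, an effect already present for free transport. Free transport is bounded on $H^{s,p}$, so Theorem \ref{thm:ill} is a nonlinear phenomenon.

Several of our tools come from earlier work. Strichartz estimates for free transport are due to Castella and Perthame \cite{CP}, with extensions in \cite{KT,Ov}. Dispersion in the presence of a force goes back to Bardos and Degond \cite{BD}; see also \cite{HK,Nguyen}, and \cite{GHN} for Strichartz estimates derived from short-time dispersion. The proof in our Appendix combines these known arguments. The scheme for norm inflation, in which one first creates a large Lagrangian deformation and then adds an oscillatory perturbation, is that of Bourgain and Li \cite{BoLi} for the Euler equations. For the three-dimensional Boltzmann equation, a threshold at $s=1$, produced by data concentrated on tubes through a point, was found by Chen and Holmer \cite{CH}.

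\subsection{Organization of the paper}

Section \ref{sec:apriori} contains the estimates for the linear Vlasov equation. Existence is proved in \S\ref{sec:const}, and uniqueness and continuous dependence in \S\ref{sec:unique}. The two parts of Theorem \ref{thm:ill} are proved in \S\ref{sec:inflation} and \S\ref{sec:nonexist}. The Appendix gives the proof of the Strichartz estimate.

\section{A Priori Estimate}\label{sec:apriori}

We write $z=(x,v)$ and measure matrices in the operator norm. We freely use the standard properties of $H^{\sigma,r}$ for $1<r<\infty$: the Sobolev embeddings, the identity $H^{m,r}=W^{m,r}$ for integers $m$, complex interpolation in $\sigma$, and the boundedness of $\nb^2\Delta^{-1}$ (see \cite[Chapters 5 and 6]{BeLo}). We also use the equivalence \cite{St}
\begin{equation}\label{eq:fubini}
\nrm{u}_{H^{s,p}(\R^{2n})}\simeq\nrm{\langle D_x\rangle^su}_{L^p}+\nrm{\langle D_v\rangle^su}_{L^p},\qquad s\ge0.
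\end{equation}
Minkowski's inequality, the Sobolev embedding in $x$ and H\"older's inequality in $v$ give, for $u\in\X^{s,p}_R$,
\begin{equation}\label{eq:basic}
\nrm{\rho[u]}_{H^{s,p}}+\nrm{u}_{L^r_xL^1_v}\le C_R\nrm{u}_{\X^{s,p}}
\qquad\text{if }1\le r<\infty\text{ and } s\ge\frac np-\frac nr.
\end{equation}
Since $K\in L^1+L^\infty$, the cases $r=1,2$ show that $E[u]\in L^2+L^\infty$ and $E[u]u\in L^1$ when $s\ge n/p-n/2$.

From now until the end of \S\ref{sec:unique}, we assume $s>s_c$. Since $0\le s_c<n/p$, we can fix $q\in(p,\infty)$ and an integer $k$ by
\begin{equation}\label{eq:q}
s_c<\frac nq<\min\Big\{s,\frac np\Big\},\qquad k=\lfloor s\rfloor+1.
\end{equation}
Then $H^{s,q}(\R^n)\subset C^\alpha(\R^n)$ for some $\alpha>0$. Constants may depend on $n,p,s,q$. Forces are measured in the norm
\[
\nrm{F}_Y=\nrm{F}_{L^\infty(\R^n)}+\nrm{\nb F}_{H^{s-1,q}(\R^n)}.
\]
We may take $r=np>n$ in \eqref{eq:basic}, which bounds $E[u]$ in $L^\infty$. Also $H^{s,p}(\R^n)\subset H^{s-1,q}(\R^n)$, because $n/p-n/q<1/p$. Hence
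\begin{equation}\label{eq:EY}
\nrm{E[u]}_Y\le C_R\nrm{u}_{\X^{s,p}},\qquad u\in\X^{s,p}_R.
\end{equation}

Let $I=[0,T]$ with $T\le1$. We call a force $F\in L^\infty(I;Y)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\int_I\big(\nrm{\nb F(t)}_{L^\infty}+\nrm{\nb F(t)}_{H^{s,q}}\big)\,dt\le\frac14.
\end{equation}
In this case, let $\Phi_{t,\tau}=(X_{t,\tau},V_{t,\tau})$ be the flow of $(v,F(t,x))$ from time $\tau$ to time $t$. It is a measure-preserving $C^1$ diffeomorphism with $|D\Phi_{t,\tau}|\le e^{5/4}$. The operator $S(t,\tau)h=h\circ\Phi_{t,\tau}^{-1}$ is an isometry of every $L^r(\R^{2n})$, and it is the propagator of
\begin{equation}\label{eq:lin}
\rd_tu+v\cdot\nb_xu+F\cdot\nb_vu=0.
\end{equation}
We extend it to $H^{-1,p}$ by $\langle S(t,\tau)h,\varphi\rangle=\langle h,\varphi\circ\Phi_{t,\tau}\rangle$.

\begin{proposition}\label{prop:apriori}
Let $F$ be admissible, $\chi=\chi(v)\in C_c^\infty(\R^n)$, $\tau\in I$ and $-1\le\sigma\le k$. Then
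\begin{align}
\sup_{t\in I}\nrm{S(t,\tau)h}_{H^{\sigma,p}}&\le C\nrm{h}_{H^{\sigma,p}},\label{eq:ap1}\\
\nrm{\rho[\chi S(\cdot,\tau)h]}_{L^p(I;H^{\sigma,q})}&\le C_\chi\nrm{h}_{H^{\sigma,p}},\label{eq:ap2}
\end{align}
with constants independent of $F$, $T$ and $\tau$.
\end{proposition}

The proof needs two lemmas. The first is the Strichartz estimate, whose proof is postponed to the Appendix.

\begin{lemma}\label{lem:str}
Let $F$ be admissible, $\tau\in I$ and $R>0$. Then
\[
\Big\Vert\int_{|v|\le R}|S(\cdot,\tau)h|\,dv\Big\Vert_{L^p(I;L^q(\R^n))}\le C_R\nrm{h}_{L^p(\R^{2n})}.
\]
\end{lemma}

The second collects two product estimates. Let $P$ be a Fourier multiplier in $x$ whose symbol is smooth, compactly supported and equal to $1$ near the origin. Since $s>n/q$,
\begin{equation}\label{eq:high}
\nrm{(1-P)F}_{L^\infty}\le C\nrm{(1-P)F}_{H^{s,q}}\le C\nrm{\nb F}_{H^{s-1,q}}.
\end{equation}

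\begin{lemma}\label{lem:prod}
For $a=a(x)$, $u=u(x,v)$ and integers $0\le j\le s$, we have
\begin{align}
\nrm{au}_{L^p}&\le C\nrm{a}_{H^{s-j,q}}\nrm{u}_{W^{j,p}},\label{eq:prod1}\\
\nrm{au}_{H^{s,p}}&\le C\nrm{a}_Y\nrm{u}_{H^{s,p}}.\label{eq:prod2}
\end{align}
\end{lemma}

\begin{proof}
Set $1/r_1=j/(sq)$ and $1/r_2=1/p-1/r_1$, so that $q\le r_1\le\infty$ and $p\le r_2<\infty$. We have
\[
\frac nq-\frac n{r_1}=(s-j)\frac n{sq},\qquad \frac np-\frac n{r_2}=j\frac n{sq},\qquad\frac n{sq}<1.
\]
Thus $H^{s-j,q}(\R^n)\subset L^{r_1}$ and $W^{j,p}(\R^n)\subset L^{r_2}$. We apply H\"older's inequality in $x$ and take the $L^p$ norm in $v$ to obtain \eqref{eq:prod1}.

For \eqref{eq:prod2}, note that each derivative of $Pa$ is bounded by a multiple of $\nrm{a}_{L^\infty}$. So multiplication by $Pa$ has the required bound on $L^p$ and $W^{k,p}$, and hence on $H^{s,p}$. For $b=(1-P)a$, we use the Kato--Ponce inequality \cite{GO} at fixed $v$:
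\[
\nrm{bu}_{H^{s,p}_x}\le C\big(\nrm{b}_{L^\infty}\nrm{u}_{H^{s,p}_x}+\nrm{b}_{H^{s,q}}\nrm{u}_{L^r_x}\big),\qquad\frac1r=\frac1p-\frac1q.
\]
Here $H^{s,p}(\R^n)\subset L^r$ because $s>n/q$. Multiplication by $b$ commutes with $\langle D_v\rangle^s$, so \eqref{eq:fubini} and \eqref{eq:high} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
By complex interpolation, it is enough to treat $\sigma=k$ and $\sigma=-1$.

\emph{The case $\sigma=k$.} By density, we may take $h\in C_c^\infty$. We may also assume that $F$ is smooth in $x$. Indeed, mollification in $x$ preserves \eqref{eq:adm}, the corresponding flows converge uniformly, and the left-hand sides are lower semicontinuous under convergence in $\mathcal D'$.

Let $u(t)=S(t,\tau)h$ and $|\mu|\le k$. Differentiating \eqref{eq:lin} gives
\begin{equation}\label{eq:duh}
\rd^\mu u(t)=S(t,\tau)\rd^\mu h+\int_\tau^tS(t,t')G_\mu(t')\,dt'.
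\end{equation}
The source $G_\mu$ is a linear combination of derivatives of $u$ of order $|\mu|$ and of terms $\rd^\nu F\cdot\nb_v\rd^{\mu-\nu}u$ with $0\ne\nu\le\mu$. Using \eqref{eq:prod1} with $j=|\nu|-1\le k-1\le s$, we obtain
\[
\nrm{G_\mu(t)}_{L^p}\le C\big(1+\nrm{\nb F(t)}_{H^{s,q}}\big)\nrm{u(t)}_{W^{k,p}}.
\]
Gronwall's inequality and \eqref{eq:adm} now give \eqref{eq:ap1}, and consequently $\nrm{G_\mu}_{L^1(I;L^p)}\le C\nrm{h}_{W^{k,p}}$. If $\rd^\mu$ involves only $x$, then $\rd^\mu\rho[\chi u]=\rho[\chi\rd^\mu u]$. By \eqref{eq:duh}, Minkowski's inequality and Lemma \ref{lem:str},
\[
\nrm{\rd^\mu\rho[\chi u]}_{L^p(I;L^q)}\le C_\chi\big(\nrm{\rd^\mu h}_{L^p}+\nrm{G_\mu}_{L^1(I;L^p)}\big)\le C_\chi\nrm{h}_{W^{k,p}}.
\]
This is \eqref{eq:ap2}.

\emph{The case $\sigma=-1$.} Write $h=H_0+\nb_z\cdot H$ with $\nrm{H_0}_{L^p}+\nrm{H}_{L^p}\le C\nrm{h}_{H^{-1,p}}$. For a measure-preserving $C^1$ diffeomorphism $\Phi$, the chain rule applied to a test function gives
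\begin{equation}\label{eq:piola}
(H_0+\nb_z\cdot H)\circ\Phi^{-1}=H_0\circ\Phi^{-1}+\nb_z\cdot\big((D\Phi\,H)\circ\Phi^{-1}\big).
\end{equation}
Since $D\Phi_{t,\tau}$ is bounded, this proves \eqref{eq:ap1}. Writing $S=S(t,\tau)$, we also obtain
\[
\rho[\chi Sh]=\rho[\chi SH_0]-\rho\big[\nb\chi\cdot S(DV_{t,\tau}H)\big]+\nb_x\cdot\rho\big[\chi S(DX_{t,\tau}H)\big].
\]
Each of the three velocity averages on the right is bounded pointwise by $C_\chi\int_{\operatorname{supp}\chi}S(|H_0|+|H|)\,dv$. Lemma \ref{lem:str} therefore gives \eqref{eq:ap2}.
\end{proof}

We next estimate differences by using the proposition at regularity $s-1$. Only one of the two forces needs to be admissible. This is why uniqueness will hold without any additional assumption on the density.

\begin{lemma}\label{lem:diff}
Let $F_1$ be admissible and $F_2\in L^\infty(I;Y)$. For $i=1,2$, let $f_i:I\to\X^{s,p}_R$ be bounded, continuous in $\mathcal D'$, and solve \eqref{eq:lin} with force $F_i$. Put $N=\sup_I\nrm{f_2}_{H^{s,p}}$. Then, for all $t\in I$,
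\[
\nrm{E[f_2]-E[f_1]}_{L^p(0,t;Y)}\le C_R\big(\nrm{f_2(0)-f_1(0)}_{\X^{s,p}}+N\nrm{F_2-F_1}_{L^1(0,t;Y)}\big).
\]
Moreover, if $F_1=F_2$ and $f_1(0)=f_2(0)$, then $f_1=f_2$.
\end{lemma}

\begin{proof}
The difference $w=f_2-f_1$ solves \eqref{eq:lin} with force $F_1$ and source $G=-\nb_v\cdot((F_2-F_1)f_2)$. By \eqref{eq:prod2},
\[
\nrm{G(\tau)}_{H^{s-1,p}}\le CN\nrm{(F_2-F_1)(\tau)}_Y.
\]
Let $\Phi$ and $S$ be the flow and propagator of $F_1$. For $\varphi\in C_c^\infty$, the function $(\tau,z)\mapsto\varphi(\Phi_{t,\tau}(z))$ is Lipschitz, has compact support, and solves \eqref{eq:lin} almost everywhere. By mollification it is a legitimate test function, since $w$, $vw$, $F_1w$ and $(F_2-F_1)f_2$ are integrable. Testing with it yields
\[
w(t)=S(t,0)w(0)+\int_0^tS(t,\tau)G(\tau)\,d\tau.
\]
This proves the last assertion.

Denote by $D(t)$ the expression in parentheses in the statement. Choose $\chi=1$ on $\{|v|\le R\}$, and apply \eqref{eq:ap2} with $\sigma=s-1$ to the cutoffs $\chi$ and $v\chi$. With Minkowski's inequality, this gives
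\[
\nrm{\rho[w]}_{L^p(0,t;H^{s-1,q})}+\nrm{\rho[vw]}_{L^p(0,t;H^{s-1,q})}\le C_RD(t).
\]
The first term controls $\nb E[w]$ in $L^p_tH^{s-1,q}$, and by \eqref{eq:high} it controls $(1-P)E[w]$ in $L^p_tL^\infty$. For the low frequencies, the continuity equation gives $\rd_tPE[w]=-\kappa P\nb\Delta^{-1}\nb\cdot\rho[vw]$. By Bernstein's inequality and \eqref{eq:EY},
\[
\sup_{[0,t]}\nrm{PE[w]}_{L^\infty}\le C_R\nrm{w(0)}_{\X^{s,p}}+C\nrm{\rho[vw]}_{L^1(0,t;H^{s-1,q})}\le C_RD(t).\qedhere
\]
\end{proof}

\section{Construction of Solution}\label{sec:const}

We prove Theorem \ref{thm:main}(i). The symmetry $f\mapsto f(-t,x,-v)$ reduces the whole theorem to positive times.

Fix $f_0\in\X^{s,p}_Q$ with norm at most $A$, and put $R=Q+1$. For admissible $F$, define $f^F(t)=S(t,0)f_0$. This is a distributional solution of \eqref{eq:lin}, and by \eqref{eq:ap1},
\[
\sup_I\nrm{f^F}_{\X^{s,p}}\le N:=CA.
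\]
Moreover, $f^F\in C(I;\X^{s,p})$. Indeed, for $h\in C_c^\infty$, the map $t\mapsto S(t,0)h$ is continuous in $L^1\cap L^p$ and bounded in $W^{k,p}$. Since $k>s$, it is continuous in $\X^{s,p}$. The general case follows from \eqref{eq:ap1} and the density of $C_c^\infty$ in $\X^{s,p}$.

Let $L=C_RN$, with $C_R$ from \eqref{eq:EY}, and set
\[
\mathcal B=\{F\text{ admissible}:\nrm{F}_{L^\infty(I;Y)}\le L\}.
\]
We give $\mathcal B$ the metric of $L^1(I;Y)$. It contains $0$ and is complete: a Cauchy sequence has a subsequence converging in $Y$ for almost every $t$, and the defining bounds pass to the limit by lower semicontinuity and Fatou's lemma.

We claim that $F\mapsto E[f^F]$ is a contraction of $\mathcal B$ if $T$ is small in terms of $A$ and $Q$. If $TL\le1$, velocities change by at most $1$ along the flow, so $f^F(t)\in\X^{s,p}_R$. Then \eqref{eq:EY} gives $\nrm{E[f^F]}_{L^\infty(I;Y)}\le L$. Next, \eqref{eq:ap2} with $\sigma=s$ gives
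\begin{equation}\label{eq:rho}
\nrm{\rho[f^F]}_{L^p(I;H^{s,q})}\le C_RA,
\end{equation}
and therefore
\[
\int_I\big(\nrm{\nb E[f^F]}_{L^\infty}+\nrm{\nb E[f^F]}_{H^{s,q}}\big)\,dt\le C_RAT^{1-1/p}.
\]
For small $T$ this is at most $1/4$, so $\mathcal B$ is mapped into itself. Finally, Lemma \ref{lem:diff} and H\"older's inequality in time give
\[
\nrm{E[f^{F_2}]-E[f^{F_1}]}_{L^1(I;Y)}\le C_RNT^{1-1/p}\nrm{F_2-F_1}_{L^1(I;Y)}.
\]
The claim follows after decreasing $T$.

If $F$ is the fixed point, then $f=f^F\in C(I;\X^{s,p}_{Q+1})$ solves \eqref{eq:VP}. By \eqref{eq:rho}, its density belongs to $L^p(I;C^\alpha)$. \qed

\section{Uniqueness of Solution}\label{sec:unique}

We prove Theorem \ref{thm:main}(ii) and (iii). Let $f_1$ be a solution constructed in \S\ref{sec:const}, and let $f_2$ be any solution of class $\X^{s,p}$ on $[0,T']\subset I$. The force $E[f_1]$ is admissible, and $E[f_2]\in L^\infty(0,T';Y)$ by \eqref{eq:EY}. Thus Lemma \ref{lem:diff} applies. Set
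\[
y(t)=\nrm{E[f_2]-E[f_1]}_{L^p(0,t;Y)}<\infty,\qquad d=\nrm{f_2(0)-f_1(0)}_{\X^{s,p}}.
\]
For $0\le t<t+\delta\le T'$, the lemma gives
\[
y(t+\delta)\le C'\big(d+y(t)+\delta^{1-1/p}y(t+\delta)\big),
\]
where $C'$ depends only on bounds for the norms and velocity supports of the solutions. The last term can be absorbed when $C'\delta^{1-1/p}\le1/2$. Iterating finitely many times from $y(0)=0$, we obtain
\begin{equation}\label{eq:lip}
\nrm{E[f_2]-E[f_1]}_{L^p(0,T';Y)}\le C''\nrm{f_2(0)-f_1(0)}_{\X^{s,p}}.
\end{equation}
If the data agree, then so do the forces, and $f_1=f_2$ by the last assertion of Lemma \ref{lem:diff}. This proves (ii).

For (iii), let $f_0^i\to f_0$ in $\X^{s,p}_Q$, with all norms at most $A$. Let $f^i,f$ be the solutions and $S^i,S$ the propagators of their forces. By \eqref{eq:lip}, the forces converge in $L^1(I;L^\infty)$. By \eqref{eq:adm} and Gronwall's inequality, the flows converge uniformly. Hence, for $h\in C_c^\infty$, we have $S^i(\cdot,0)h\to S(\cdot,0)h$ in $C(I;L^1\cap L^p)$. This sequence is bounded in $L^\infty(I;W^{k,p})$ and $k>s$, so it converges in $C(I;\X^{s,p})$. Now write
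\[
f^i(t)-f(t)=S^i(t,0)(f_0^i-h)+(S^i-S)(t,0)h+S(t,0)(h-f_0).
\]
By \eqref{eq:ap1}, $\limsup_i\sup_I\nrm{f^i-f}_{\X^{s,p}}\le C\nrm{f_0-h}_{\X^{s,p}}$. Letting $h\to f_0$ completes the proof of Theorem \ref{thm:main}. \qed

\section{Norm Inflation}\label{sec:inflation}

From now on, $0<s\le s_c$. We use the classical theory in the following form \cite{Horst,Glassey}. A non-negative $f_0\in C_c^\infty$ has a unique maximal smooth solution on an interval $[0,T^*)$, with compact support locally uniformly in time. If $T^*<\infty$, then its velocity support is unbounded on $[0,T^*)$.

Such a solution is given by $f(t)=f_0\circ\Phi_t^{-1}$, where $\Phi_t=\Phi_{t,0}$. The force is a gradient, so $D\Phi_t$ is a symplectic matrix, and therefore
\begin{equation}\label{eq:symp}
|D\Phi_t(z)^{-1}|=|D\Phi_t(z)|.
\end{equation}
Let $B_\eps=\{|z|<\eps\}$. We first show that small data can deform phase space by an arbitrarily large amount in a short time.

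\begin{proposition}\label{prop:deform}
Let $0<\eps<1$ and $M>1$. There exist a non-negative $g_0\in C_c^\infty(B_\eps)$ with $\nrm{g_0}_{\X^{s,p}}\le\eps$, a time $t_*\in(0,\eps]$ and a point $z_*\in B_\eps$, such that the smooth solution $g$ exists on $[0,t_*]$ and its flow satisfies $|D\Phi_{t_*}(z_*)|>M$.
\end{proposition}

\begin{proof}
\emph{Step 1: the data.} Fix $\eta\in C_c^\infty((-1,1))$ with $0\le\eta\le1$ and $\eta=1$ on $[-1/2,1/2]$. Let $x\wedge v=(x_iv_l-x_lv_i)_{i<l}$ be the angular momentum. For $j\ge1$, define $u_j\in C_c^\infty(B_\eps)$ by
\[
u_j(z)=
\begin{cases}
\eta(|z|/\eps)\,\eta(2^j|x\wedge v|)&\text{if }s_c=(n-1)/p,\\
2^{jn}\,\eta(2^j|z|/\eps)&\text{otherwise}.
\end{cases}
\]
In the first case $n\ge2$, since $s_c>0$. We claim that, for every integer $m\ge0$,
\begin{equation}\label{eq:uj}
\nrm{u_j}_{W^{m,p}}\le C_{\eps,m}2^{j(m-s_c)}.
\end{equation}
In the second case, this follows by scaling. In the first case, derivatives of order at most $m$ are bounded by $C_{\eps,m}2^{jm}$. For fixed $v\neq0$, the support in $x$ lies in a cylinder of length $2$ and radius $2^{-j}/|v|$. So the support of $u_j$ has measure at most
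\[
C\int_{|v|\le1}(2^{-j}/|v|)^{n-1}dv\le C2^{-j(n-1)},
\]
and \eqref{eq:uj} follows.

Let $(\Delta_l)_{l\ge0}$ be the inhomogeneous Littlewood--Paley projections on $\R^{2n}$. Use \eqref{eq:uj} with $m=0$ when $l\le j$, and with some $m>s_c$ when $l>j$. This gives
\[
2^{ls_c}\nrm{\Delta_lu_j}_{L^p}\le C_\eps2^{-c|l-j|}
\]
for some $c>0$. Put $r=\min\{p,2\}>1$. The embedding $B^{s_c}_{p,r}\subset H^{s_c,p}$ \cite[Theorem 6.4.4]{BeLo} and Young's inequality for sequences give $\nrm{u_1+\dots+u_J}_{H^{s_c,p}}\le C_\eps J^{1/r}$. Thus, for $a>0$,
\[
g_0:=\frac aJ\sum_{j=1}^Ju_j\qquad\text{satisfies}\qquad\nrm{g_0}_{\X^{s,p}}\le C_\eps aJ^{1/r-1}.
\]
Set $T=\min\{\eps,1/(2M)\}$ and $c_0=\omega_n(\eps/(2M))^n$. We first choose $a$ so that
\begin{equation}\label{eq:a}
ac_0T>2nM,
\end{equation}
and then choose $J$ so that $\nrm{g_0}_{\X^{s,p}}\le\eps$.

\emph{Step 2: the density at the origin.} The datum is invariant under $(x,v)\mapsto(Ox,Ov)$ for all $O\in O(n)$. By uniqueness, so is $g(t)$. Hence the force $E=E[g]$ is central, $x\wedge v$ is conserved along characteristics, and
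\begin{equation}\label{eq:origin}
\Phi_t(0)=0,\qquad\nb E(t,0)=\frac\kappa n\,\rho[g](t,0)\,\mathrm{Id}.
\end{equation}
Suppose, for contradiction, that $|D\Phi_t|\le M$ on $B_\eps$ for all $t\in[0,T]\cap[0,T^*)$. For these times $g(t)$ is supported in $B_{M\eps}$. The continuation criterion then gives $T^*>T$.

Let $t\le T$ and $|z|<\eps/M$. The curve $\theta\mapsto\Phi_t^{-1}(\theta z)$, $0\le\theta\le1$, starts at $0$. By \eqref{eq:symp}, its speed is at most $M|z|<\eps$ as long as it stays in $B_\eps$. So it never leaves $B_\eps$, and
\[
|\Phi_t^{-1}(z)|\le M|z|.
\]
In addition, the point $\Phi_t^{-1}(0,v)$ has zero angular momentum. In the first case of the definition of $u_j$, it follows that $u_j(\Phi_t^{-1}(0,v))=1$ for $|v|\le\eps/(2M)$. In the second case, $u_j(\Phi_t^{-1}(0,v))=2^{jn}$ for $|v|\le2^{-j}\eps/(2M)$. In both cases the integral in $v$ is at least $c_0$, so
\begin{equation}\label{eq:rho-low}
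\rho[g](t,0)\ge ac_0\qquad\text{for }0\le t\le T.
\end{equation}

\emph{Step 3: the linearized flow.} Let $e_1\in\R^n$ be a unit vector. By \eqref{eq:origin}, we have $D\Phi_t(0)(e_1,0)=(y(t)e_1,\dot y(t)e_1)$, where
\[
\ddot y=\frac\kappa n\,\rho[g](t,0)\,y,\qquad y(0)=1,\quad\dot y(0)=0.
\]
Our assumption gives $|\dot y|\le M$, so $y\ge1/2$ on $[0,T]$. Integrating the equation and using \eqref{eq:rho-low}, we find
\[
M\ge|\dot y(T)|\ge\frac{ac_0T}{2n}
\]
for either sign of $\kappa$. This contradicts \eqref{eq:a}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ill}(i)]
Take $g,t_*,z_*$ from Proposition \ref{prop:deform}, and write $\Phi=\Phi_{t_*}$. In this proof, $c$ and $C$ depend only on $n,p,s$.

\emph{Step 1: the perturbation.} By \eqref{eq:symp}, there is a unit vector $e\in\R^{2n}$ with $|D\Phi(z_*)e|<1/M$. Choose $0\le\psi\in C_c^\infty(B_\eps)$ with $\nrm{\psi}_{L^p}=1$, such that $|D\Phi\,e|<1/M$ on its support. Let $f^\lambda$ be the smooth solution with datum
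\[
f^\lambda_0=g_0+\eps\lambda^{-s}\psi(z)\big(1+\cos(\lambda e\cdot z)\big)\ge0.
\]
Interpolation between $L^p$ and an integer order Sobolev space gives $\nrm{f_0^\lambda}_{\X^{s,p}}\le C\eps$ for all large $\lambda$. In the same way, $f_0^\lambda\to g_0$ in $\X^{s_1,p_1}$ as $\lambda\to\infty$, whenever $0<s_1<s$ and $1<p_1<\infty$.

\emph{Step 2: convergence of the flows.} Choose a non-integer $\beta$, then $s_1$, and then $p_1\ge2$, so that
\[
\max\{0,s-1\}<\beta<s_1-\frac n{p_1}<s_1<s.
\]
Then $s_1>s_c(n,p_1)$, so Theorem \ref{thm:main} holds in $\X^{s_1,p_1}$. Let $T_1$ be the time it provides for
\[
A=1+\sup_{[0,t_*]}\nrm{g}_{\X^{s_1,p_1}},\qquad Q=2+\int_0^{t_*}\nrm{E[g]}_{L^\infty}dt.
\]
We claim that $f^\lambda$ exists on $[0,t_*]$ for large $\lambda$, and that $f^\lambda\to g$ in $C([0,t_*];\X^{s_1,p_1}_{Q+1})$. Suppose that this holds with $t_*$ replaced by some $t_0<t_*$, as it does for $t_0=0$. By \eqref{eq:EY}, the forces converge uniformly on $[0,t_0]$. Hence $f^\lambda(t_0)$ belongs to $\X^{s_1,p_1}_Q$ and has norm at most $A$ for large $\lambda$. Theorem \ref{thm:main} extends the convergence up to time $\min\{t_0+T_1,t_*\}$. By uniqueness and the continuation criterion, the extended solutions are the smooth ones. Finitely many steps prove the claim.

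By \eqref{eq:basic} and the embedding $H^{s_1,p_1}(\R^n)\subset C^\beta$, the forces $E[f^\lambda]$ are bounded in $L^\infty(0,t_*;C^{1+\beta})$. They also converge uniformly to $E[g]$. Let $\Phi_\lambda$ be their flows at time $t_*$. Then $\Phi_\lambda^{\pm1}$ are bounded in $C^{1+\beta}$ on compact sets and converge uniformly to $\Phi^{\pm1}$. Since $1+\beta>\max\{1,s\}$, interpolation gives
\begin{equation}\label{eq:flowconv}
\Phi_\lambda\to\Phi\ \text{ in }C^1_{\rm loc},\qquad
\varphi\circ\Phi_\lambda^{-1}\to\varphi\circ\Phi^{-1}\ \text{ in }H^{s,p}\quad\text{for all }\varphi\in C_c^\infty.
\end{equation}
Taking $\varphi=g_0$ and $\varphi=\psi$, we obtain
\begin{equation}\label{eq:split}
f^\lambda(t_*)-g(t_*)=\eps\lambda^{-s}w_\lambda+o(1)\ \text{ in }H^{s,p},\qquad
w_\lambda:=\big(\psi\cos(\lambda e\cdot z)\big)\circ\Phi_\lambda^{-1}.
\end{equation}

\emph{Step 3: growth of the norm.} We have $\psi\cos(\lambda e\cdot z)=H_0+\nb_z\cdot H$, where
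\[
H=\big(\lambda^{-1}\psi\sin(\lambda e\cdot z)+\lambda^{-2}\rd_e\psi\cos(\lambda e\cdot z)\big)e,\qquad
H_0=-\lambda^{-2}\rd_e^2\psi\cos(\lambda e\cdot z).
\]
By \eqref{eq:piola}, \eqref{eq:flowconv} and the choice of $e$, for large $\lambda$,
\[
\nrm{w_\lambda}_{H^{-1,p}}\le C\lambda^{-1}\nrm{\psi\,D\Phi_\lambda e}_{L^p}+O(\lambda^{-2})\le\frac C{M\lambda}.
\]
Since $\Phi_\lambda$ preserves measure, $\nrm{w_\lambda}_{L^p}^p\to\frac1{2\pi}\int_0^{2\pi}|\cos\theta|^pd\theta$. The interpolation inequality
\[
\nrm{w_\lambda}_{L^p}^{1+s}\le C\nrm{w_\lambda}_{H^{s,p}}\nrm{w_\lambda}_{H^{-1,p}}^s
\]
then shows that $\nrm{w_\lambda}_{H^{s,p}}\ge c(M\lambda)^s$. By \eqref{eq:split}, for large $\lambda$,
\[
\nrm{f^\lambda(t_*)}_{H^{s,p}}+\nrm{g(t_*)}_{H^{s,p}}\ge c\eps M^s.
\]
Choose $M$ at the outset so that $c\eps M^s\ge2/\eps$. Then one of $f^\lambda$ and $g$ has norm at least $1/\eps$ at time $t_*$, while both data have norm at most $C\eps$. Replacing $\eps$ by a small multiple of itself proves the statement.
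\end{proof}

\section{Non-existence of Solution}\label{sec:nonexist}

We deduce Theorem \ref{thm:ill}(ii) from norm inflation by a Baire category argument. Assume that $n\ge2$, $0<s\le s_c$ and $s\ge n/p-n/2$. By \eqref{eq:basic}, solutions of class $\X^{s,p}$ are bounded in $L^1\cap L^2_xL^1_v$. We need a weak--strong uniqueness statement and a compactness statement. The first uses the commutator argument of DiPerna and Lions \cite{DL}.

\begin{lemma}\label{lem:ws}
Let $f$ be a solution of class $\X^{s,p}$ on $[0,T]$, and let $g$ be a smooth compactly supported solution on $[0,T]$ with $g(0)=f(0)$. Then $f=g$.
\end{lemma}

\begin{proof}
Put $w=f-g$ and $b=(v,E[f])$. Then $\rd_tw+\nb_z\cdot(bw)=G:=-E[w]\cdot\nb_vg$, and
\[
\nrm{G}_{L^1}\le\nrm{w}_{L^1}\sup_{x'}\iint|K(x-x')||\nb_vg|\,dxdv\le C_g\nrm{w}_{L^1}.
\]
Let $\theta_\delta$ be a standard mollifier in $z$, and put $w_\delta=\theta_\delta*w$. Then $\rd_tw_\delta+b\cdot\nb w_\delta=\theta_\delta*G+r_\delta$, where
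\[
r_\delta(z)=\int\big(b(z)-b(z')\big)\cdot\nb\theta_\delta(z-z')\,w(z')\,dz'.
\]
Fix a time. We have $\nb E[f]\in L^2$, since $\rho[f]\in L^2$. Bounding the difference quotients of $E[f]$ in $L^2$ and using the Cauchy--Schwarz inequality in $x$, we get
\[
\nrm{r_\delta}_{L^1}\le C\big(\nrm{w}_{L^1}+\nrm{\nb E[f]}_{L^2}\nrm{w}_{L^2_xL^1_v}\big)
\]
uniformly in $\delta$. If $w$ is replaced by a function in $C_c^\infty$, then $r_\delta=b\cdot\nb w_\delta-\theta_\delta*(b\cdot\nb w)$ tends to $0$ in $L^1$. By density in $L^1\cap L^2_xL^1_v$, the same holds for $w$ itself. Dominated convergence then gives $r_\delta\to0$ in $L^1([0,T]\times\R^{2n})$.

The functions $bw_\delta$ and $b\cdot\nb w_\delta$ belong to $L^\infty_tL^1_z$, and $b$ is divergence-free. Multiplying the equation for $w_\delta$ by $\operatorname{sgn}w_\delta$ and integrating gives
\[
\nrm{w_\delta(t)}_{L^1}\le\int_0^t\big(\nrm{G}_{L^1}+\nrm{r_\delta}_{L^1}\big)\,d\tau.
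\]
We let $\delta\to0$ and apply Gronwall's inequality to conclude that $w=0$.
\end{proof}

For an integer $m\ge1$, let $\mathcal F_m$ be the set of data that admit a solution on $[0,1/m]$ with $f(t)\in\X^{s,p}_m$ and $\nrm{f(t)}_{\X^{s,p}}\le m$ for all $t$.

\begin{lemma}\label{lem:closed}
If $f_0^i\in\mathcal F_m$ and $f_0^i\to f_0$ in $\mathcal D'$, then $f_0\in\mathcal F_m$.
\end{lemma}

\begin{proof}
Let $f^i$ be corresponding solutions. The fluxes $vf^i$ and $E[f^i]f^i$ are bounded in $L^\infty_tL^1_z$. So, for each test function $\varphi(z)$, the functions $t\mapsto\langle f^i(t),\varphi\rangle$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence satisfies $f^i(t)\rightharpoonup f(t)$ in $H^{s,p}$ for every $t$. The limit is continuous in $\mathcal D'$, satisfies $f(0)=f_0$, and obeys the same bounds on the norm and the support.

It remains to pass to the limit in the nonlinear term. Fix $t$. The densities $\rho[f^i]$ are bounded in $L^1$ and converge weakly in $L^2$ to $\rho[f]$. Split $K=K\mathbf 1_{|x|\le L}+K\mathbf 1_{|x|>L}$. Convolution with the first part, which is integrable, is compact from $L^2$ to $L^2_{\rm loc}$. The second part contributes $O(L^{1-n})$ in $L^\infty$, uniformly in $i$. Since $n\ge2$, it follows that $E[f^i]\to E[f]$ in $L^2_{\rm loc}$. Also, $\rho[f^i\nb_v\varphi]\rightharpoonup\rho[f\nb_v\varphi]$ in $L^2$, with supports in a fixed compact set. Therefore
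\[
\int f^iE[f^i]\cdot\nb_v\varphi\,dz\to\int fE[f]\cdot\nb_v\varphi\,dz.
\]
By dominated convergence in time, $f$ solves \eqref{eq:VP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ill}(ii)]
Let $\mathcal Z$ be $\X^{s,p}_Q$ or its non-negative cone. It is a complete metric space, and each $\mathcal F_m\cap\mathcal Z$ is closed by Lemma \ref{lem:closed}. Every datum with a solution of class $\X^{s,p}$ on some $[0,T]$ lies in some $\mathcal F_m$. By Baire's theorem, it suffices to show that $\mathcal F_m\cap\mathcal Z$ has empty interior in $\mathcal Z$.

Suppose that it contains the ball of $\mathcal Z$ with center $h_0$ and radius $r>0$. Take $f_0$ and $t_*$ from part (i), with $\eps<\min\{r,Q,1/m\}$. Then $h_0(x,v)+f_0(x+ie_1,v)$ belongs to $\mathcal F_m$ for every $i\in\mathbb N$. By translation invariance, so does $h_0(x-ie_1,v)+f_0(x,v)$. This sequence converges to $f_0$ in $\mathcal D'$, so $f_0\in\mathcal F_m$ by Lemma \ref{lem:closed}. By Lemma \ref{lem:ws}, the corresponding solution agrees on $[0,t_*]$ with the smooth solution $f$. Hence
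\[
m<\eps^{-1}\le\nrm{f(t_*)}_{H^{s,p}}\le m,
\]
which is a contradiction.
\end{proof}

\appendix

\section{Proof of the Strichartz Estimate}

We prove Lemma \ref{lem:str} by combining the Jacobian estimate of \cite{BD} with the duality argument of \cite{CP,KT}. The constants depend on the force only through the bound $\int_I\nrm{\nb F}_{L^\infty}dt\le1/4$. We begin with the dispersive estimate.

\begin{lemma}\label{lem:disp}
Let $F$ be admissible, $2<a<\infty$ and $a'=a/(a-1)$. For $t\ne\tau$ in $I$ and $u_1,u_2\ge0$,
\[
\int u_1\,(u_2\circ\Phi_{t,\tau})\,dz\le C|t-\tau|^{-n(1-2/a)}\nrm{u_1}_{L^{a'}_xL^a_v}\nrm{u_2}_{L^{a'}_xL^a_v}.
\]
\end{lemma}

\begin{proof}
For fixed $\tau$ and $z$, the matrix $Z(t)=D_vX_{t,\tau}(z)$ satisfies
\[
Z(t)=(t-\tau)\,\mathrm{Id}+\int_\tau^t(t-t')\,\nb F(t',X_{t',\tau}(z))\,Z(t')\,dt'.
\]
The quantity $\Lambda=\sup_{t\ne\tau}|Z(t)/(t-\tau)-\mathrm{Id}|$ is finite, since $Z$ is bounded. By \eqref{eq:adm} and $T\le1$, it satisfies $\Lambda\le(1+\Lambda)/4$, so $\Lambda\le1/3$. Thus, for fixed $x$, the map $v\mapsto X_{t,\tau}(x,v)/(t-\tau)$ differs from the identity by a $\frac13$-Lipschitz map. It is therefore injective, and $|\det D_vX_{t,\tau}|\ge(2|t-\tau|/3)^n$. Changing variables in $v$, we get, for $m_1,m_2\ge0$ on $\R^n$,
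\begin{equation}\label{eq:disp}
\iint m_1(x)\,m_2(X_{t,\tau}(x,v))\,dvdx\le C|t-\tau|^{-n}\nrm{m_1}_{L^1}\nrm{m_2}_{L^1}.
\end{equation}

Now normalize $\nrm{u_i}_{L^{a'}_xL^a_v}=1$, and define
\[
A_i(x)=\nrm{u_i(x,\cdot)}_{L^a},\qquad m_i=A_i^{a'},\qquad W_i=m_i\,(u_i/A_i)^a,
\]
with $W_i=0$ where $A_i=0$. Then $\int m_i\,dx=\int W_i\,dz=1$ and $u_i=W_i^{1/a}m_i^{1-2/a}$. We apply H\"older's inequality with exponents $a$, $a$ and $a/(a-2)$. Since $\Phi_{t,\tau}$ preserves measure, this gives
\[
\int u_1\,(u_2\circ\Phi_{t,\tau})\,dz\le\Big(\iint m_1(x)\,m_2(X_{t,\tau}(x,v))\,dvdx\Big)^{1-2/a}.
\]
The lemma follows from \eqref{eq:disp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:str}]
Put $a=2q/p>2$ and $\gamma=n(1-2/a)=n-np/q$. The inequality $n/q>(n-1)/p$ from \eqref{eq:q} says exactly that $\gamma<1$. For $u=u(t,z)\ge0$, Lemma \ref{lem:disp} and Young's inequality in time give
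\begin{align*}
\Big\Vert\int_Iu(t)\circ\Phi_{t,\tau}\,dt\Big\Vert_{L^2}^2
&=\int_I\int_I\int u(t')\,\big(u(t)\circ\Phi_{t,t'}\big)\,dz\,dt\,dt'\\
&\le C\int_I\int_I|t-t'|^{-\gamma}\nrm{u(t)}_{L^{a'}_xL^a_v}\nrm{u(t')}_{L^{a'}_xL^a_v}\,dt\,dt'
\le C\nrm{u}_{L^2_tL^{a'}_xL^a_v}^2.
\end{align*}
By duality, $\nrm{S(\cdot,\tau)h}_{L^2_tL^a_xL^{a'}_v}\le C\nrm{h}_{L^2}$. We apply this to $|h|^{p/2}$. Since $S(t,\tau)|h|^{p/2}=|S(t,\tau)h|^{p/2}$, we obtain
\[
\nrm{S(\cdot,\tau)h}_{L^p_tL^q_xL^\ell_v}\le C\nrm{h}_{L^p},\qquad\frac1\ell=\frac2p-\frac1q.
\]
The inequality $n/q>2n/p-n$ from \eqref{eq:q} says exactly that $\ell>1$. H\"older's inequality on $\{|v|\le R\}$ completes the proof.
\end{proof}

\end{document}
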